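\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem \ref{surface}}
\newtheorem*{thmB}{Theorem \ref{threemfd}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\HH}{\mathbb H^2}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PML}{\mathrm{PML}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}

\begin{document}

\title{Prodense subgroups of word-hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a torsion-free word-hyperbolic group in which a closed surface subgroup of infinite index maps onto every proper quotient. This answers a question of Gelander and Glasner, by adapting an idea from the work of Niblo and Williams on engulfing.
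\end{abstract}

\maketitle

\section{Introduction}

A subgroup is profinitely dense if it maps onto every finite quotient of the ambient group, or equivalently if no proper finite index subgroup engulfs it. A word-hyperbolic group can have finitely generated proper subgroups of this kind: apply the Rips construction \cite{Rips} to an infinite finitely presented group without non-trivial finite quotients, and take the kernel. Of course this kernel dies in an infinite quotient. Gelander and Glasner \cite{GG} introduced a stronger notion of density, in which the infinite quotients are tested as well.

\begin{defn}
A subgroup $H$ of a group $G$ is \emph{prodense} if $HN=G$ for every non-trivial normal subgroup $N$ of $G$.
\end{defn}

For a non-elementary word-hyperbolic group this is a severe condition, since such a group is SQ-universal \cite{Ol} and so has uncountably many quotients. Nevertheless Gelander and Glasner showed that, in the absence of finite normal subgroups, proper prodense subgroups always exist. Their construction uses ping-pong to adjoin infinitely many generators, as does the earlier construction by Niblo and Williams \cite[Section 6]{NW} of a subgroup mapping onto a prescribed countable family of quotients.

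In \cite[Section 9]{GG} they raised the question whether a proper prodense subgroup of a non-elementary word-hyperbolic group can be finitely generated. This does happen in higher rank, their example being $\PSL_2(\Z)<\PSL_2(\Z[1/p])$. In negative curvature the known results all point the other way:

\begin{itemize}
\item In free groups and surface groups a finitely generated proper subgroup is not even profinitely dense, by the theorems of Hall \cite{Hall} and Scott \cite{Scott}.
\item A quasi-convex subgroup of infinite index in a non-elementary word-hyperbolic group is never prodense. This is due to Minasyan \cite{Minasyan}; see also \cite{AGM}.
\item A lattice in $\PSL_2(\mathbb C)$ has no finitely generated proper prodense subgroup, by work of Glasner, Souto and Storm \cite{GSS} and of Minasyan \cite{Minasyan}.
\end{itemize}

The Rips construction does yield finitely generated maximal subgroups of infinite index \cite[Section 9]{GG}, but these contain an infinite normal subgroup and so are not prodense. Nor does the recent failure of residual finiteness for word-hyperbolic groups \cite{OAI} decide the question, since that concerns finite quotients. We show that a finitely generated example exists, and that it can be taken to be a surface group.

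\begin{thmA}
There is a torsion-free word-hyperbolic group $G$ with a prodense subgroup $C$ of infinite index which is the fundamental group of a closed surface. The group $G$ is an amalgam of two closed surface groups over $C$, and $C$ has finite index in both factors.
\end{thmA}

Our second result shows that the groups covered by the theorem of Glasner, Souto and Storm also occur as prodense subgroups.

\begin{thmB}
Every closed hyperbolic $3$-manifold has a finite cover whose fundamental group is a prodense subgroup of infinite index in some torsion-free word-hyperbolic group.
\end{thmB}

The idea comes from \cite{NW}, which in turn adapts an argument of Long \cite{Long}. There a generator $g$ is replaced by $xgx$, where $x$ is a high power of an element in a suitable profinite closure. The high power makes the new generators play ping-pong, while the closure, which contains $x$, still recovers $g$.

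We apply this to the gluing map of an amalgam. We start from two surface groups in an irreducible lattice of $\SL_2(\mathbb R)\times\SL_2(\Q_p)$, and reglue them by a high power $\alpha^m$ of a pseudo-Anosov automorphism. The high power makes the amalgam word-hyperbolic. We also arrange that an element of the amalgam induces $\alpha^{2m}$ on the edge group. For odd $p$ the pro-$p$ closure of $\langle\alpha^{2m}\rangle$ contains $\alpha^m$, so the twist can be undone to any prescribed accuracy. Normal subgroups are then forced to behave as they do in the lattice.

Word-hyperbolic groups obtained by regluing graphs of surfaces were first constructed by Min \cite{Min}, following Mosher \cite{Mosher}. Our proof of hyperbolicity is a version of their argument, included for completeness. Passing from local actions on a tree to normal subgroups is a familiar technique from Burger and Mozes \cite{BM}. For related work on commensurated subgroups see \cite{CKRW,LMM}. The new point is the control of \emph{all} normal subgroups of the reglued group, in Proposition \ref{normal}.

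\section{Surfaces and laminations}

Here we collect the geometric tools. General references are \cite{CB,FLP,MP}.

Let $S=\HH/C$ be a closed orientable hyperbolic surface of genus $g$. We regard a measured geodesic lamination $\mu$ on $S$ as a $C$-invariant one on $\HH$. We write $|\mu|$ for its support and $\mu(x,y)$ for the measure of the set of leaves separating $x$ from $y$. A \emph{pseudo-Anosov lamination} is one of the two invariant laminations of a pseudo-Anosov mapping class. We use the following standard facts.

\begin{itemize}
\item[(L1)] A pseudo-Anosov lamination is uniquely ergodic and has no atoms. Each half-leaf is dense in its support in $S$, and its complementary regions are finite sided ideal polygons. Its lift to any finite cover is again a pseudo-Anosov lamination.
\item[(L2)] The space $\PML(S)$ of projective measured laminations is a sphere of dimension $6g-7$. A pseudo-Anosov class $\gamma$ has two fixed points $\gamma^\pm$ in it, with different supports, and $\gamma^n\to\gamma^+$ uniformly on compact sets missing $\gamma^-$. The pairs $(\gamma^+,\gamma^-)$ are dense in $\PML(S)\times\PML(S)$.
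\item[(L3)] If $\gamma,\delta$ are pseudo-Anosov classes with no common fixed point, then $\gamma^n\delta^{-n}$ is pseudo-Anosov for all large $n$ \cite[Theorem 1.4]{FM}.
\end{itemize}

Call an automorphism $\alpha$ of $C$ pseudo-Anosov if its outer class is. Choose a bi-Lipschitz homeomorphism $f$ of $\HH$ with $f(cx)=\alpha(c)f(x)$. Through its action on the circle at infinity, $f$ permutes the leaves of each invariant lamination. We label these laminations $\mu^+,\mu^-$ so that $f^{\pm1}$ carries any set of leaves of $\mu^\pm$ to a set with $\lambda$ times its measure, where $\lambda>1$ is the dilatation.

\begin{lem}\label{stretch}
There is a constant $\kappa$, and for each $m\geq1$ a constant $b_m$, such that for all $x,y\in\HH$
$$d(f^{\pm m}x,f^{\pm m}y)\geq\kappa^{-1}\lambda^m\mu^\pm(x,y)-b_m.$$
\end{lem}

\begin{proof}
By symmetry we need only treat $\mu=\mu^+$. By stability of quasi-geodesics there is an $r$ such that, for each leaf $\ell$, the curve $f(\ell)$ lies in the $r$-neighbourhood of the leaf $\ell'$ with the same endpoints.

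Suppose that $\ell$ separates $x$ from $y$, so that $f(\ell)$ separates $fx$ from $fy$. The complement of the $r$-neighbourhood of $\ell'$ has just one component on each side of $\ell'$. Hence $\ell'$ either separates $fx$ from $fy$ or passes within $r$ of one of them. By cocompactness the leaves meeting a ball of radius $r$ have uniformly bounded measure. Thus $\mu(fx,fy)\geq\lambda\mu(x,y)-b$ for some constant $b$.

Cocompactness also gives a $\kappa$ with $\mu(x,y)\leq\kappa(d(x,y)+1)$ for all $x,y$. Iterate the first inequality $m$ times and then apply the second.
\end{proof}

\begin{lem}\label{fill}
If $\nu,\nu'$ are pseudo-Anosov laminations with different supports on a closed hyperbolic surface, then there is a constant $\kappa$ such that for all $x,y\in\HH$
$$\nu(x,y)+\nu'(x,y)\geq\kappa^{-1}d(x,y)-\kappa.$$
\end{lem}

\begin{proof}
Transverse measure is additive along geodesics. So it suffices to find an $n$ such that the two measures of every geodesic segment of length $n$ sum to at least $1/n$.

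If there is no such $n$, take a counterexample for each $n$ and translate the midpoints into a compact set. A subsequence converges to a complete geodesic $\ell$. This geodesic crosses no leaf of either lamination transversely, since a crossing would give a definite amount of measure to all nearby segments.

Therefore $\ell$ is either a leaf of $\nu$ or a diagonal of a complementary polygon. In both cases a ray of $\ell$ is asymptotic to a half-leaf of $\nu$, so by (L1) its set of accumulation points in the surface is the support of $\nu$. The same reasoning shows that this set is the support of $\nu'$, a contradiction.
\end{proof}

By a \emph{graph of surfaces} we mean a finite connected graph of spaces whose vertex spaces are closed hyperbolic surfaces, and whose edge cylinders are attached by smooth finite covering maps, not necessarily local isometries. Its universal cover $X$ consists of copies $X_v$ of $\HH$, indexed by the vertices of the Bass--Serre tree and joined by slabs. Crossing the slab over an edge $e$ from $v$ to $w$ defines a bi-Lipschitz homeomorphism $\tau_e\colon X_v\to X_w$.

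A \emph{$\rho$-thin hallway of length $2n$} consists of a geodesic $v_{-n},\dots,v_n$ in the tree and points $x_i,y_i\in X_{v_i}$ with $d_X(x_i,x_{i+1})\leq\rho$ and $d_X(y_i,y_{i+1})\leq\rho$. Let $l_i$ be the distance from $x_i$ to $y_i$ in $X_{v_i}$. We need the following case of the combination theorem of Bestvina and Feighn \cite{BF}; for this formulation see also \cite[Theorem 4.3]{MS}.

\begin{thm}[Bestvina, Feighn]\label{combination}
Suppose there is an $n\geq1$ with the following property: for every $\rho$ there is an $L$ such that each $\rho$-thin hallway of length $2n$ with $l_0\geq L$ satisfies $\max(l_{-n},l_n)\geq2l_0$. Then the fundamental group of the graph of surfaces is word-hyperbolic.
\end{thm}

\begin{cor}\label{criterion}
Suppose there is a constant $b$ such that, for any two distinct edges $e,e'$ leaving a vertex $v$ and any $x,y\in X_v$,
$$\max\{d(\tau_ex,\tau_ey),\,d(\tau_{e'}x,\tau_{e'}y)\}\geq3d(x,y)-b.$$
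Then the fundamental group of the graph of surfaces is word-hyperbolic.
\end{cor}

\begin{proof}
The group acts properly and cocompactly on $X$, so the vertex spaces are uniformly properly embedded. Consider a $\rho$-thin hallway of length $2$. Measured in the vertex spaces, the points $x_{\pm1},y_{\pm1}$ lie within a distance $\rho'$ of the images of $x_0,y_0$ under the two maps $\tau_e$, where $\rho'$ depends only on $\rho$. Hence $\max(l_{-1},l_1)\geq3l_0-b-2\rho'$, which is at least $2l_0$ once $l_0\geq b+2\rho'$.
\end{proof}

\section{Congruence subgroups}

Fix a prime $p\geq7$. Let $\mathcal O$ be a maximal order in the rational quaternion algebra ramified exactly at $2$ and $3$. Let $\Lambda$ be the group of elements of $\mathcal O[1/p]$ which have norm one and are congruent to $1$ modulo $5$.

The group $\Lambda$ lies in the principal congruence subgroup of $\SL_2(\Z_5)$, so it is torsion-free. In particular $-1\notin\Lambda$, and $\Lambda$ embeds in both $\PSL_2(\mathbb R)$ and $\PSL_2(\Q_p)$. By strong approximation it is dense in $\SL_2(\Q_p)$, and its intersection with any compact open subgroup of $\SL_2(\Q_p)$ is a cocompact Fuchsian group. See \cite{Vigneras} for these facts.

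Thus $\Lambda$ acts faithfully on the Bruhat--Tits tree $T$ of $\SL_2(\Q_p)$ \cite[Chapter II]{Serre}. Let $e_0$ be the standard edge, let $A$ and $B$ be the stabilisers in $\Lambda$ of its endpoints, and put $I=A\cap B$. These are closed surface groups acting on the same copy of $\HH$. The group $I$ consists of the elements of $\Lambda$ whose $p$-adic matrices have the form
$$\begin{pmatrix}x&y\\ pz&w\end{pmatrix},\qquad x,y,z,w\in\Z_p.$$
Let $F<I$ be the subgroup defined by $x\equiv\pm1\pmod p$. By density, $F$ is normal in $I$ with quotient $\mathbb F_p^\times/\{\pm1\}$.

Let $K_A$ and $K_B$ be the kernels of the actions of $A$ and $B$ on the $p+1$ edges at their respective vertices. For $k\geq0$ let $I_k$ be the pointwise stabiliser in $\Lambda$ of the $k$-neighbourhood of $e_0$, so that $I_0=I$.

\begin{lem}\label{lattice}
\begin{itemize}
\item[(i)] The groups $A/K_A$ and $B/K_B$ are isomorphic to the simple group $\PSL_2(\mathbb F_p)$, acting on the $p+1$ edges as on the projective line. Both $K_A$ and $K_B$ lie in $F$.
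\item[(ii)] We have $I_{k+1}=\bigcap_{g\in A\cup B}gI_kg^{-1}$ and $\bigcap_kI_k=1$.
\item[(iii)] For $k\geq1$ the group $I_k$ is normal in $F$, and $F/I_k$ is a finite $p$-group.
\end{itemize}
\end{lem}

\begin{proof}
The first part of (i) follows from density. The elements of $K_A$ are congruent to $\pm1$ modulo $p$. The same holds for $K_B$ after conjugating by $\mathrm{diag}(1,p)$, which does not change diagonal entries. So both kernels lie in $F$.

The edges $ge_0$, for $g\in A\cup B$, are exactly those which meet $e_0$. Their $k$-neighbourhoods have the $(k+1)$-neighbourhood of $e_0$ as union. Together with faithfulness this gives (ii).

For (iii), note that $I_k\leq K_A\leq F$. The matrices of the displayed form in $\SL_2(\Z_p)$ with $x\equiv1\pmod p$ form a pro-$p$ group, which contains $F$ up to sign, and $-1$ acts trivially on $T$.
\end{proof}

From now on $C$ denotes a subgroup with $F<C\leq I$ and $C\neq F$, and $S=\HH/C$.

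\begin{defn}
An automorphism $\alpha$ of $C$ is \emph{$p$-small} if $\alpha(F)=F$ and for each $k\geq1$ there is an $i$ such that
$$\alpha^n(c)\in cI_k\quad\text{for all }c\in C\text{ and all }n\in p^i\Z.$$
\end{defn}

\begin{lem}\label{small}
Every automorphism of $C$ has a positive power which is $p$-small.
\end{lem}

\begin{proof}
Put $\Phi=F^p[F,F]$. Since $C$ is finitely generated, some positive power $\alpha$ of the given automorphism preserves $F$ and acts trivially on the finite group $C/\Phi$.

Given $k\geq 1$, let $D$ be the intersection of $\Phi$ with all the normal subgroups of $F$ of index $|F:I_k|$. Then $D\leq I_k$, the group $F/D$ is a finite $p$-group, and $D$ is characteristic in $F$. In particular $D$ is normal in $C$ and $\alpha$-invariant.

Now $\alpha$ acts trivially on the Frattini quotient of $F/D$. By Burnside's theorem some $\beta=\alpha^{p^j}$ acts trivially on $F/D$. It also acts trivially on $C/F$. So for $c\in C/D$ we have $\beta(c)=cu$ with $u\in F/D$, and then $\beta^n(c)=cu^n$ for all $n$. Hence $\alpha$ acts on $C/D$ with order a power of $p$.
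\end{proof}

Finally we identify the laminations to be avoided. Let $\mathcal Z\subset\PML(S)$ be the set of classes of measured laminations which are invariant under some subgroup of $A$, or of $B$, properly containing $C$.

\begin{lem}\label{generic}
The set $\mathcal Z$ is closed and nowhere dense. If $\mu$ is a pseudo-Anosov lamination on $S$ with $[\mu]\notin\mathcal Z$, then the stabiliser of $|\mu|\subset\HH$ in each of $A$ and $B$ is $C$.
\end{lem}

\begin{proof}
There are only finitely many of the subgroups $C'$ in question. Each contributes the image of $\PML(\HH/C')$ under the continuous injection given by lifting. This is a sphere of smaller dimension than $\PML(S)$, so it is closed and has empty interior.

Suppose that $C'$ preserves $|\mu|$. The sum of the translates of $\mu$ over $C'/C$ is a $C'$-invariant transverse measure with support $|\mu|$. By unique ergodicity it is a multiple of $\mu$, so $[\mu]\in\mathcal Z$.
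\end{proof}

\section{Hyperbolicity}

Let $\alpha$ be a pseudo-Anosov automorphism of $C$, with $f$, $\lambda$ and $\mu^\pm$ as in Section 2. Let $J$ be one of the sets $\{+1\}$ and $\{+1,-1\}$. For $m\geq1$ form a graph of groups with two vertices, carrying $A$ and $B$, and with one edge for each $\epsilon\in J$. This edge carries the group $C$, which maps to $A$ by inclusion and to $B$ by $\alpha^{\epsilon m}$. Write $G(\alpha,m,J)$ for its fundamental group.

\begin{prop}\label{hyperbolic}
Suppose that the supports $k|\mu^\epsilon|$, for $(kC,\epsilon)\in A/C\times J$, are pairwise distinct, and that so are the supports $k|\mu^{-\epsilon}|$, for $(kC,\epsilon)\in B/C\times J$. Then $G(\alpha,m,J)$ is torsion-free and word-hyperbolic for all large $m$.
\end{prop}

\begin{proof}
The group is torsion-free because its vertex groups are. We realise it by a graph of surfaces with vertex spaces $\HH/A$ and $\HH/B$. The cylinder $S\times[0,1]$ for the edge $\epsilon$ is attached to $\HH/A$ by the natural covering. It is attached to $\HH/B$ by the map of $S$ induced by $f^{\epsilon m}$, which we may take to be smooth, followed by the natural covering.

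The edges leaving a vertex of type $A$ in the Bass--Serre tree are indexed by the pairs $(kC,\epsilon)\in A/C\times J$. For such an edge $e$, the map $\tau_e$ is $f^{\epsilon m}k^{-1}$ followed by an isometry. Put $\nu_e=k\mu^\epsilon$. Lemma \ref{stretch} gives
$$d(\tau_ex,\tau_ey)\geq\kappa^{-1}\lambda^m\nu_e(x,y)-b_m.$$

The group $K_A$ is normal in $A$ and has finite index in $C$. So by (L1) each $\nu_e$ is a pseudo-Anosov lamination on the closed surface $\HH/K_A$. For $e\neq e'$ the supports of $\nu_e$ and $\nu_{e'}$ differ by hypothesis, and Lemma \ref{fill} gives
$$\max\{\nu_e(x,y),\nu_{e'}(x,y)\}\geq\tfrac12\bigl(\kappa^{-1}d(x,y)-\kappa\bigr).$$
There are finitely many pairs of laminations and they do not depend on $m$. We may therefore use a single constant $\kappa$, independent of $m$, in both inequalities. Once $\lambda^m\geq6\kappa^2$ we obtain
$$\max\{d(\tau_ex,\tau_ey),\,d(\tau_{e'}x,\tau_{e'}y)\}\geq3d(x,y)-\tfrac12\lambda^m-b_m.$$

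At a vertex of type $B$ the same argument applies, using the maps $f^{-\epsilon m}k^{-1}$, the laminations $k\mu^{-\epsilon}$ and the surface $\HH/K_B$. The result now follows from Corollary \ref{criterion}.
\end{proof}

\section{A prodense surface subgroup}

Let $G=G(\alpha,m,J)$, and take the edge $\epsilon=+1$ as maximal tree. We identify $A$ with its image in $G$, and write $\theta\colon B\to G$ for the other vertex embedding. Thus
$$\theta(\alpha^m(c))=c\qquad\text{for all }c\in C.$$
The Bass--Serre tree is locally finite, so $C$ is commensurable with each of its conjugates in $G$.

\begin{prop}\label{normal}
Suppose that $G$ is word-hyperbolic, that $\alpha$ is $p$-small, and that there is an element $a\in G$ with $aca^{-1}=\alpha^{2m}(c)$ for all $c\in C$. Then for every non-trivial normal subgroup $N$ of $G$, the subgroup $CN$ contains both $A$ and $\theta(B)$.
\end{prop}

\begin{proof}
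Put $R=N\cap C$. We proceed in three steps.

\smallskip
\emph{Step 1: $R$ is non-trivial.} Take $1\neq n\in N$. The subgroup $C'=C\cap n^{-1}Cn$ has finite index in $C$, and $ncn^{-1}c^{-1}\in R$ for all $c\in C'$. If $R$ were trivial then $n$ would centralise the surface group $C'$. But in a torsion-free word-hyperbolic group the centraliser of a non-trivial element is cyclic.

\smallskip
\emph{Step 2: at least one of $N\cap A$ and $N\cap\theta(B)$ is not contained in $C$.} Suppose to the contrary that both are equal to $R$. We show by induction that $R\leq I_k$ for all $k$. By Lemma \ref{lattice}(ii) this contradicts Step 1.

The case $k=0$ is clear. Assume that $R\leq I_k$, and let $w\in R$. By Lemma \ref{lattice}(ii) we must show that $gwg^{-1}\in I_k$ for all $g\in A\cup B$, the product being taken in $\Lambda$. If $g\in A$ then $gwg^{-1}\in N\cap A=R\leq I_k$, as required.

Now let $g\in B$. Since $\alpha$ is $p$-small, we may choose $i$ so that $\beta=\alpha^{p^im}$ satisfies
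\begin{equation}\label{close}
\beta(c)\in cI_{k+1}\qquad\text{for all }c\in C.
\end{equation}
As $p$ is odd we can write $p^i=2j+1$. Define an embedding $\theta'\colon B\to G$ by $\theta'(h)=a^{-j}\theta(h)a^j$. For $c\in C$ we have
\begin{equation}\label{untwist}
\theta'(\beta(c))=a^{-j}\,\theta\bigl(\alpha^m(\alpha^{2jm}(c))\bigr)\,a^j=a^{-j}\alpha^{2jm}(c)a^j=c.
\end{equation}
Moreover $a$ normalises both $N$ and $C$, so $N\cap\theta'(B)=a^{-j}Ra^j=R$.

Consider $u=g\beta(w)g^{-1}\in B$. By \eqref{untwist} its image
$$w'=\theta'(u)=\theta'(g)\,w\,\theta'(g)^{-1}$$
lies in $N\cap\theta'(B)=R$, and hence in $I_k$. Since $\theta'$ is injective, \eqref{untwist} shows that $u=\beta(w')$. So by \eqref{close},
$$u\in w'I_{k+1}\subset I_k.$$
On the other hand, \eqref{close} and Lemma \ref{lattice}(ii) give
$$u\in(gwg^{-1})(gI_{k+1}g^{-1})\subset(gwg^{-1})I_k.$$
Therefore $gwg^{-1}\in I_k$, and the induction is complete.

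\smallskip
\emph{Step 3: conclusion.} Put $N_A=N\cap A$ and $N_B=\theta^{-1}(N)$. These are normal subgroups of $A$ and $B$, with $N_A\cap C=R$ and $N_B\cap C=\alpha^m(R)$. By Step 2 one of them is not contained in $C$.

If $N_A\not\leq C$ then $A=N_AK_A$, because $A/K_A$ is simple and $K_A\leq C$. Intersecting with $C$ gives $C=RK_A$. As $K_A\leq F\neq C$, it follows that $R\not\leq F$. If instead $N_B\not\leq C$, the same argument gives $\alpha^m(R)\not\leq F$.

Since $\alpha(F)=F$, in either case neither $R$ nor $\alpha^m(R)$ is contained in $F$. So $N_A\not\leq K_A$ and $N_B\not\leq K_B$. By simplicity $A=N_AK_A$ and $B=N_BK_B$. Both $K_A$ and $\theta(K_B)$ lie in $C$, so $A$ and $\theta(B)$ lie in $CN$.
\end{proof}

It remains to supply the element $a$. In a single amalgam it can be obtained as a product of two elements which each invert $\alpha$ modulo inner automorphisms.

\begin{thm}\label{surface}
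There is a torsion-free word-hyperbolic group $G$ with a prodense subgroup $C$ of infinite index which is the fundamental group of a closed surface. The group $G$ is an amalgam of two closed surface groups over $C$, and $C$ has finite index in both factors.
\end{thm}

\begin{proof}
Take $p=13$, so that $I/F$ is cyclic of order $6$. Let $C$ be the subgroup of index two in $I$ which contains $F$. Fix $s\in I\setminus C$, and let $\sigma$ be the automorphism of $C$ given by conjugation by $s$. As a mapping class of $S$, $\sigma$ is an involution.

Conjugation by $s$ permutes the subgroups in the definition of $\mathcal Z$, so $\sigma\mathcal Z=\mathcal Z$. A projective class fixed by the involution $\sigma$ is represented by an $I$-invariant measured lamination, so every fixed point of $\sigma$ lies in $\mathcal Z$.

By (L2) and Lemma \ref{generic} there is a pseudo-Anosov class $\gamma$ with $\gamma^\pm\notin\mathcal Z$ and $\sigma\gamma^+\neq\gamma^-$. Then $\gamma$ and $\delta=\sigma\gamma\sigma^{-1}$ have no common fixed point. Let $U$ be a closed neighbourhood of $\gamma^+$ which misses $\mathcal Z$ and $\delta^+$.

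By (L2) and (L3), for large $n$ the class $\psi=\gamma^n\delta^{-n}$ is pseudo-Anosov and maps $U$ into itself. Its attracting fixed point therefore lies in $U$, and so outside $\mathcal Z$. Also
$$\sigma\psi\sigma^{-1}=\delta^n\gamma^{-n}=\psi^{-1}.$$
Hence $\sigma$ interchanges the two fixed points of $\psi$, and neither lies in $\mathcal Z$.

By Lemma \ref{small} there is a $p$-small automorphism $\alpha$ of $C$ representing a positive power of $\psi$. By Lemma \ref{generic}, each of $|\mu^+|$ and $|\mu^-|$ has stabiliser $C$ in both $A$ and $B$. This is the hypothesis of Proposition \ref{hyperbolic} for $J=\{+1\}$. So for large $m$ the amalgam
$$G=G(\alpha,m,\{+1\})=A*_C\theta(B)$$
is torsion-free and word-hyperbolic.

The elements $s$ and $\theta(s)$ of $G$ both normalise $C$. They induce the automorphisms $\sigma$ and $\alpha^{-m}\sigma\alpha^m$ respectively. Thus $s\,\theta(s)^{-1}$ induces $\sigma\alpha^{-m}\sigma^{-1}\alpha^m$, which agrees with $\alpha^{2m}$ up to an inner automorphism of $C$. Multiplying by a suitable element of $C$, we obtain an element $a\in G$ which induces exactly $\alpha^{2m}$.

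Proposition \ref{normal} now shows that $CN=G$ for every non-trivial normal subgroup $N$. Finally $C$ is a proper subgroup of both factors of the amalgam, so it has infinite index in $G$.
\end{proof}

In particular $G$ acts faithfully on a locally finite tree with surface group stabilisers, and every non-trivial normal subgroup of $G$ is transitive on the edges of this tree.

\section{Prodense 3-manifold subgroups}

With two edges in place of one, the element $a$ comes for free as a stable letter, and $\alpha$ can be prescribed up to powers and conjugacy.

\begin{thm}\label{threemfd}
Every closed hyperbolic $3$-manifold has a finite cover whose fundamental group is a prodense subgroup of infinite index in some torsion-free word-hyperbolic group.
\end{thm}

\begin{proof}
By Agol's theorem \cite{Agol} the manifold $M$ has an orientable finite cover which fibres over the circle, with a closed orientable surface $\Sigma$ as fibre. The monodromy is pseudo-Anosov \cite{Thurston}.

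By Dirichlet's theorem there is a prime $p\geq7$ such that $\chi(\Sigma)$ divides $p+1$. Take $C=I$. Then $\chi(S)=(p+1)\chi(\HH/A)$ is a multiple of $\chi(\Sigma)$, so $S$ is homeomorphic to a finite cover of $\Sigma$. Lifting a power of the monodromy gives a pseudo-Anosov class $\psi$ on $S$ whose mapping torus is a finite cover of $M$.

Use (L2) to choose a pseudo-Anosov class $\gamma$ with $\gamma^+\notin\mathcal Z$ and $\gamma^-\neq\psi^\pm$. After conjugating $\psi$ by a high power of $\gamma$, we may assume that $\psi^\pm\notin\mathcal Z$. Let $\alpha$ be a $p$-small automorphism of $C$ representing a positive power of $\psi$.

We check the hypothesis of Proposition \ref{hyperbolic} for $J=\{+1,-1\}$. Suppose that $h|\mu^\epsilon|=|\mu^{\epsilon'}|$ with $h\in A$. Then $|\mu^{\epsilon'}|$ is invariant under $hCh^{-1}$, so $hCh^{-1}=C$ by Lemma \ref{generic}. Distinct points of the projective line have distinct stabilisers in $\PSL_2(\mathbb F_p)$, so $C=I$ is its own normaliser in $A$. Hence $h\in C$, and then $\epsilon=\epsilon'$. The same argument applies to $B$. So $G=G(\alpha,m,J)$ is torsion-free and word-hyperbolic for large $m$.

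The group $G$ is generated by $A$, $\theta(B)$ and a stable letter $a$, which satisfies
$$a^{-1}ca=\theta(\alpha^{-m}(c))=\alpha^{-2m}(c)\qquad\text{for all }c\in C.$$
Thus $E=\langle C,a\rangle$ is the semidirect product $C\rtimes_{\alpha^{2m}}\Z$, which is the fundamental group of a finite cover of $M$. Moreover $G=(A*_C\theta(B))*_CE$, so $E$ has infinite index.

If $N$ is a non-trivial normal subgroup of $G$, then $EN$ contains $a$, and by Proposition \ref{normal} it contains $A$ and $\theta(B)$. Hence $EN=G$.
\end{proof}

Neither of the subgroups we have constructed is maximal, since $C<A$ and $E<\langle E,A\rangle\neq G$. Our results therefore leave open the finer question whether a non-elementary word-hyperbolic group can have a finitely generated subgroup which is both maximal and prodense.

\end{document}
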